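\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{corB}{Corollary B}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\bP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cE}{\mathcal E}
\newcommand{\cD}{\mathcal D}
\newcommand{\bM}{\mathbf M}
\newcommand{\bW}{\mathbf W}
\newcommand{\bK}{\mathbf K}
\newcommand{\be}{\mathbf e}
\newcommand{\bb}{\mathbf b}
\newcommand{\alog}{a^{\log}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\vol}{vol}
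\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ddiv}{div}

\begin{document}

\title[Nefness of the stable moduli part]{Nefness of the stable moduli part in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f\colon X\to Z$ be a fibration between normal projective varieties over an algebraically closed field of characteristic $p>0$. Let $(X,B)$ be a pair with log canonical geometric generic fibre such that $K_X+B$ is the pull-back of a $\Q$-Cartier divisor on $Z$. We prove that the moduli b-divisor is the sum of an effective wild part and a nef b-divisor which commutes with all alterations of $Z$. There is no restriction on $p$ or on the dimensions, and neither the minimal model program nor resolution of singularities is used. As a corollary, the moduli part is always pseudo-effective, and it is nef when $Z$ is a curve.
\end{abstract}

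\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

Suppose that $f\colon X\to Z$ is a fibration and that $K_X+B\sim_\Q f^*J$. The canonical bundle formula writes
\[
J=K_Z+B_Z+M_Z,
\]
where the discriminant part $B_Z$ records the log canonical thresholds of the fibres over prime divisors. The same recipe on all birational models of $Z$ turns the moduli part $M_Z$ into a b-divisor $\bM$. In characteristic $0$, if the generic fibre is log canonical, then $\bM$ is nef and commutes with generically finite base change. This goes back to Kawamata and Ambro \cite{Kaw,Amb} and rests on Hodge theory. It is now known that $\bM$ is even b-semiample \cite{BFMT}.

In characteristic $p>0$, positivity of the moduli part can fail if the geometric generic fibre is not log canonical \cite[Example 3.5]{Wit}. When it is log canonical, there are canonical bundle formulas in relative dimension one \cite{CTX,Wit} and for globally $F$-split fibres \cite{DS,Eji}. In a related direction, $K_{X/Z}$ is pseudo-effective for smooth $X$ and $Z$ if the geometric generic fibre is integral and not uniruled \cite{Pat}. The closest result to ours is due to Benozzo \cite{Ben}, who combines the approach of \cite{ACSS} with Frobenius base change. She proves that $M_Z$ is nef if $Z$ is a curve and $p>2$, assuming the log minimal model program, inversion of adjunction and log resolutions up to the dimension of $X$. Her result is unconditional for threefolds when $p>5$.

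Over a base of higher dimension the statement itself must be changed. Wild ramification can make $\bM$ fail to be nef, even for an isotrivial genus one fibration with smooth total space (Example~\ref{ex}). We show that Frobenius base change removes this obstruction, and that there is no other obstruction to nefness.

Let $\bM^{(e)}$ be the moduli b-divisor of the base change of $f$ along the $e$-th power of the Frobenius of $Z$. The source of this morphism is $Z$ again, so $\bM^{(e)}$ is a b-divisor on $Z$.

\begin{thmA}[see Theorem~\ref{main}]
Let $f\colon X\to Z$ be a fibration between normal projective varieties over an algebraically closed field of characteristic $p>0$. Let $(X,B)$ be a pair such that $B$ is effective on the generic fibre, the geometric generic fibre is normal and log canonical, and $K_X+B\sim_\Q f^*J$. Then the sequence $p^{-e}\bM^{(e)}$ decreases to a b-divisor $\bM^\infty$ with real coefficients, and:
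\begin{itemize}
\item[(i)] $J=K_Z+B_Z+W_Z+M^\infty_Z$, where $\bW:=\bM-\bM^\infty$ is effective;
\item[(ii)] the formation of $\bM^\infty$ commutes with base change by every alteration of $Z$, separable or not;
\item[(iii)] $\bM^\infty$ is nef: its trace on every normal projective alteration of $Z$ is movable.
\end{itemize}
\end{thmA}

We call $\bM^\infty$ the \emph{stable moduli part} and $\bW$ the \emph{wild part}. Without resolutions it is not clear a priori that the thresholds defining $B_Z$ are finite, or that almost all of them equal $1$. We prove that they are finite, and that the sums defining the divisors above converge absolutely in the space of numerical classes. The sums are finite if the geometric generic fibre has a log resolution, for instance if it has dimension at most $3$.

\begin{corB}[see Corollary~\ref{cor}]
In the setting of Theorem A, the moduli part is pseudo-effective on every normal projective model of $Z$. In particular, if $Z$ is a curve, then $M_Z$ is nef.
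\end{corB}

Thus the $K$-trivial theorem of \cite{Ben} holds unconditionally, in all dimensions and for all $p$. Nefness in Theorem A is meant in the sense of Weil b-divisors, as in \cite{DF}. We do not prove that $\bM^\infty$ descends to a model. Whenever it does, it is nef there in the usual sense (Corollary~\ref{cor}). Nor do we treat the fibrations with $K_X+B$ only $f$-nef that are also studied in \cite{Ben}.

The proof comes down to an inequality on a surface $S$ in the base. If $C\subset S$ is a regular curve with $C^2<0$, then $M_S\cdot C$ is bounded below by a constant \emph{independent of the fibration}. This constant disappears in the Frobenius limit. To prove the inequality, we extend the section ring of the generic fibre over $S\setminus C$ using valuations that almost compute the log canonical thresholds. Across $C$ we take the largest extension that is nef on $C$, using elementary transformations as in \cite{Lan}. We then compare the second terms of two Riemann--Roch expansions. The use of extremal lattices is modelled on the use of Harder--Narasimhan filtrations for CM line bundles \cite{CP,XZ}, and on the K-semistability of log canonical Calabi--Yau pairs \cite{Oda}.

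There are two main difficulties. The first is that the extended ring need not be finitely generated. In Section~\ref{s-RR} we bound the second term of its Hilbert function by comparing degrees $m$ and $pm$. A recursion of this kind appears for Hilbert--Kunz functions in \cite{HMM}, and the coefficient we obtain is analogous to the one studied in characteristic $0$ in \cite{Li,Tru}. The second difficulty is that no single model sees all the valuations involved. In Section~\ref{s-frob} we measure log discrepancies of arbitrary valuations by means of Frobenius, in the spirit of \cite{Can,Tem}, and we prove that divisorial valuations control them. Compactness of the Zariski--Riemann space then replaces a log resolution.

\section{Notation and conventions}

\begin{itemize}
\item We fix an algebraically closed field $k$ of characteristic $p>0$. Apart from algebraic closures, completions and residue fields, all fields are finitely generated over $k$. All valuations are trivial on $k$.
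\item Varieties may be defined over such a field $\kappa$. Dimensions, degrees and intersection numbers are then taken over $\kappa$.
\item Canonical sheaves are absolute; in particular $\omega_L:=\det\Omega_{L/k}$. A regular projective curve $T$ satisfies $\deg K_T=-2\chi(\cO_T)$.
\item A \emph{model} of a field is a normal projective variety with that function field. A \emph{divisorial valuation} is a positive multiple of some $\ord_E$. Its restriction to a subfield is divisorial or trivial.
\item A \emph{b-divisor} is a function on divisorial valuations which is homogeneous of degree one. We do not require its traces to be finite sums. A \emph{Cartier} b-divisor is one determined by a $\Q$-Cartier divisor on a model. It can be evaluated at any valuation by means of a local equation.
\item The \emph{movable cone} of a normal projective variety is the closed cone spanned by the numerical classes of Weil divisors whose linear system has no fixed component. It contains the push-forward of every nef class on an alteration.
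\end{itemize}

\subsection{Logarithmic orders}
Let $w=c\ord_E$ on $L$. For $\sigma\in\omega_L$ put $w(\sigma):=c(\ord_E\sigma+1)$, and put $w(\sigma):=0$ if $w$ is trivial. If $L\subseteq L'$, and $w'$ is divisorial on $L'$ with restriction $w$, then
\begin{equation}\label{logpull}
w'(\sigma\wedge d\log y_1\wedge\dots\wedge d\log y_j)\ge w(\sigma)
\qquad (y_i\in L'^*,\ j=\operatorname{trdeg}L'/L).
\end{equation}
Indeed, the forms with a logarithmic pole along $E$ are generated by a wedge product of forms $d\log y$. Orders and divisors of elements of $\omega_L^{\otimes r}$ are always divided by $r$.

\subsection{Generic members}\label{ss-generic}
Let $A$ be very ample on a normal projective variety $Y$ of dimension at least $2$ over $\kappa$. The \emph{generic member} of $|A|$ is a variety over a purely transcendental extension of $\kappa$. Its map to $Y$ is a localisation of a projective bundle. So it is regular over the regular locus of $Y$, and its function field is purely transcendental over $\kappa(Y)$. Each of its prime divisors is either the preimage of a prime divisor of $Y$, with the Gauss extension as valuation, or has a valuation trivial on $\kappa(Y)$.

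\subsection{Volumes}
Let $U_\bullet$ be a graded linear series of rational functions on a projective variety of dimension $d$. Its \emph{moving part} in degree $m$ is the nef Cartier b-divisor $P_m$ with $\ord_EP_m=-\min_{s\in U_m}\ord_Es$. We use the following results, which hold over any field.

\begin{theorem}[{\cite[\S8]{Cut14}, \cite{Cut15}; cf.\ \cite{BFJ}}]\label{cut}
\leavevmode
\begin{itemize}
\item[(i)] If $U_m$ defines a birational map for $m\gg0$, then the limits
\[
\vol(U):=\lim d!\dim U_m/m^d=\lim (P_m/m)^d
\]
exist and agree.
\item[(ii)] Let $D$ be a big $\R$-Cartier class. There are birational morphisms $\pi_j$ and decompositions $\pi_j^*D\equiv P_j+N_j$, with $P_j$ nef and $N_j$ effective, such that $P_j^d\to\vol(D)$ and
\[
d\,P_j^{d-1}\cdot\pi_j^*G\longrightarrow \tfrac{d}{dt}\big|_{t=0}\vol(D+tG)
\]
for every class $G$. Taking $G=D$ gives $P_j^{d-1}\cdot N_j\to0$.
\end{itemize}
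\end{theorem}

We also use the Hodge index theorem and two standard inequalities for nef classes: the Khovanskii--Teissier inequality $(P^i\cdot Q^{d-i})^d\ge(P^d)^i(Q^d)^{d-i}$, and Siu's inequality $\vol(P-Q)\ge P^d-dP^{d-1}\cdot Q$.

\section{Moduli and discriminant parts}

From now on $f$, $B$ and $J$ are as in Theorem A. Put $K:=k(Z)$ and $L:=k(X)$. Let $F$ be the generic fibre; we may assume $n:=\dim F\ge1$. For every extension $K'$ of $K$ the variety $F_{K'}$ is normal. For $K'/K$ finite the pair $(F_{K'},B)$ is log canonical, since a discrepancy smaller than $-1$ stays so after normalised base change to $\overline K$.

\subsection{A valuative formula}
Choose $r>0$ and $\omega\in(\Omega^n_{L/K})^{\otimes r}$ whose divisor on $F$ is $-B|_F$, with the convention on dividing by $r$ made above. For $0\neq\theta\in\omega_K$ we write $\omega\theta\in\omega_L^{\otimes r}$ for $\omega\wedge\theta^{\otimes r}$.

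\begin{definition}
Let $v$ be a divisorial valuation of $K$. For a divisorial valuation $w$ of $L$ with $w|_K=v$, set
\[
\alog(w):=w(\omega\theta)-v(\theta),\qquad\text{and}\qquad \mu(v):=\inf_w\alog(w)\in[-\infty,\infty).
\]
These numbers do not depend on $\theta$. For any extension $K'$ of $K$, we define them in the same way using $F_{K'}$. We write $\mu(\Gamma)$ for $\mu(\ord_\Gamma)$.
\end{definition}

Represent $K_X$ by $\ddiv(\omega\theta)$ and $K_Z$ by $\ddiv\theta$. We may choose $J$ in its class so that $K_X+B=f^*J$. If $w|_K=\ord_\Gamma$, then the log discrepancy of $w$ for $(X,B)$ is $\alog(w)+1+\ord_\Gamma(K_Z-J)$. Hence the log canonical threshold over $\Gamma$ is $\gamma_\Gamma=\mu(\Gamma)+1+\ord_\Gamma(K_Z-J)$. As $B_Z=\sum(1-\gamma_\Gamma)\Gamma$, we obtain
\[
M_Z=\sum_\Gamma\mu(\Gamma)\,\Gamma .
\]
The same holds on every alteration of $Z$. In other words, the moduli b-divisor is the function $\mu$.

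We also need a non-logarithmic order. If $w=\frac1b\ord_E$ restricts to $\ord_\Gamma$, put $a(w):=\alog(w)+1-\frac1b$. Then
\begin{equation}\label{nonlog}
\ord_E(\omega\theta)=b\,\big(\ord_\Gamma\theta+a(w)\big),\qquad \alog(w)\le a(w)<\alog(w)+1 .
\end{equation}

Let $Z'$ be a normal variety with function field $K'\supseteq K$. Over a dense open subset of $Z'$, the variety $F_{K'}$ extends to a flat projective family with geometrically integral fibres, and $\omega$ is a generator at the generic point of each fibre. If $\Gamma$ meets this open set, the fibre over $\Gamma$ defines a valuation $w_\Gamma$ with $\alog(w_\Gamma)=a(w_\Gamma)=0$. We call it \emph{standard}. Standard valuations persist under base change. They also exist over every divisorial valuation of $K'$ that is trivial on $K$. In all these cases $\mu\le0$.

\subsection{Frobenius base change}

\begin{lemma}\label{bc}
Let $v$ be a divisorial valuation of a field $K_1\supseteq K$.
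\begin{itemize}
\item[(i)] If $v'$ extends $v$ to a finite extension $K'$ of $K_1$, then $\mu(v')\le\mu(v)$. If $K'/K_1$ is separable, then $\mu(v')\ge\mu(v)-\delta$, where $\delta:=v'(\theta)-v(\theta)$ is the logarithmic different.
\item[(ii)] If $v'$ is the Gauss extension of $v$ to $K_1(u)$, then $\mu(v')=\mu(v)$.
\item[(iii)] If $(F_{K_1},B)$ is log canonical, then $\mu(\ord_u)=0$ on $K_1(u)$.
\end{itemize}
\end{lemma}

\begin{proof}
Write $K=K_1$, and let $L'$ be the function field after base change. The lower bounds all follow from \eqref{logpull}. For (i) apply it to $\omega\theta$. For (ii) and (iii) apply it to $\omega\theta\wedge d\log u$; in (iii), the value of $\omega\theta$ at the restricted valuation is a log discrepancy of $(F,B)$, or zero. The upper bounds in (ii) and (iii) are given by Gauss extensions and by the standard valuation.

It remains to prove the first inequality of (i). Let $w$ be divisorial over $v$. A form is regular at a divisorial valuation exactly when its logarithmic order is positive. The trace $\Tr\colon\omega_{L'}\to\omega_L$ of Grothendieck duality preserves regular forms. Scaling by $L^*$, we deduce
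\[
\min_{w'|w}w'(\sigma)\le w(\Tr\sigma)\qquad\text{for all }\sigma\in\omega_{L'}.
\]
Choose $\theta'\in\omega_{K'}$ with $v'(\theta')=0$ and of very large order at the other extensions of $v$. It is not regular. By duality, after multiplying it by an element integral over $\cO_v$, we have $v(\Tr\theta')\le0\le v'(\theta')$.

For $\eta\in\Omega^n_{L/K}$ we have $\Tr(\eta\wedge\theta')=\eta\wedge\Tr\theta'$. So some $w'|w$ satisfies $w'(\omega\theta')\le w(\omega\Tr\theta')$. By the choice of $\theta'$, this $w'$ lies over $v'$. Therefore $\alog(w')\le\alog(w)$.
\end{proof}

\begin{definition}
Let $v_e$ be the unique extension of $v$ to $K_1^{1/p^e}$. By Lemma~\ref{bc}, the numbers $\mu(v_e)$ decrease. We set $\mu_\infty(v):=\lim_e\mu(v_e)$. The \emph{stable moduli part} $\bM^\infty$ is the function $\mu_\infty$.
\end{definition}

Under the Frobenius isomorphism $K_1^{1/p^e}\cong K_1$, the valuation $v_e$ corresponds to $p^{-e}v$. Hence $\mu(v_e)$ is the value of $p^{-e}\bM^{(e)}$ at $v$.

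\begin{proposition}\label{inv}
If $v'$ extends $v$ to a finite extension, or is a Gauss extension of $v$, then $\mu_\infty(v')=\mu_\infty(v)$.
\end{proposition}

\begin{proof}
For Gauss extensions, apply Lemma~\ref{bc}(ii) to each $K_1^{1/p^e}$. A purely inseparable finite extension lies between $K_1$ and some $K_1^{1/p^e}$, so this case follows from monotonicity. For a separable extension $K'$, the logarithmic different of $K'^{1/p^e}/K_1^{1/p^e}$ is $\delta/p^e$. Thus $0\le\mu(v_e)-\mu(v'_e)\le\delta/p^e$ whenever $\mu(v_e)$ is finite.
\end{proof}

That Frobenius base change governs all finite base changes has a counterpart for locally stable families over curves; see \cite{BP}, which builds on work of Hu and Zong.

\section{Log discrepancies and Frobenius}\label{s-frob}

\subsection{The Frobenius canonical b-divisor}
Let $L$ be a field and $0\ne\Omega\in\omega_L^{\otimes r}$. Put
\[
\rho:=[L^{1/p}:L],\qquad c:=\frac{2p}{(p-1)\rho},\qquad\text{so that } c\rho\le4 .
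\]
Write $\Omega=g\eta^{\otimes r}$. The Cartier operator $\mathcal C$ gives an $L$-linear map $\Tr_\eta\colon L^{1/p}\to L$, $a\mapsto\mathcal C(a^p\eta)/\eta$. For an $L$-basis $\be=(e_i)$ of $L^{1/p}$, set
\[
\Delta(\be):=g^{-1/r}\det\big(\Tr_\eta(e_ie_j)\big)^{c/2}\in L^*\otimes\Q .
\]
Replacing $\eta$ by $u\eta$ multiplies the determinant by $u^{\rho/p-\rho}=u^{-2/c}$. So $\Delta$ depends only on $\Omega$. A change of basis multiplies $\Delta$ by the $c$-th power of its determinant.

Let $x_1,\dots,x_N$ be a $p$-basis and take $\eta=dx_1\wedge\dots\wedge dx_N$. For the basis of monomials $x^{I/p}$ with $0\le I_j<p$, the matrix above is a permutation matrix. Hence
\begin{equation}\label{monomial}
\Delta\big((x^{I/p})_I\big)=g^{-1/r}.
\end{equation}

\begin{definition}
Let $Y$ be a model of $L$, and $\xi$ a valuation with centre $y\in Y$. Put
\[
\bK_Y(\xi):=\max\{-\xi(\Delta(\be)) : \be\subset\cO_{Y,y}^{1/p}\}.
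\]
For a real valuation $w$ of $L$, put
\[
\lambda(w):=\sup_\be\Big(c\sum_iw(e_i)-w(\Delta(\be))\Big),
\]
where $\be$ runs over all bases.
\end{definition}

Pass to a higher model on which the pull-back of $\cO_Y^{1/p}$, modulo torsion, is a vector bundle $\cE_Y$. The maximum above is attained at bases of $\cE_Y$. Therefore $\bK_Y$ is a Cartier b-divisor, and
\begin{equation}\label{c1}
\bK_Y\sim_\Q c\cdot c_1(\cE_Y).
\end{equation}
Clearly $\bK_{Y'}\ge\bK_Y$ if $Y'$ dominates $Y$. By \eqref{monomial}, $\bK_Y$ agrees with $\ddiv\Omega$ at the prime divisors of $Y$. Taking $x_1$ to be a uniformiser and the other $x_j$ units, \eqref{monomial} also gives
\begin{equation}\label{divisorial}
\lambda(w)\ge w(\Omega)\qquad\text{for $w$ divisorial.}
\end{equation}

\subsection{Real valuations}
Let $M/N$ be a finite field extension with basis $\bb$, and let $x$ be a non-trivial real valuation of $N$. Let $x_M$ be the minimum of the extensions of $x$ to $M$, and set
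\[
D_x(\bb):=\sup_\be\Big(\sum_i x_M(e_i)-x(\det\nolimits_\bb\be)\Big).
\]
For $M/N=L^{1/p}/L$ we have $\lambda(w)=cD_w(\bb)-w(\Delta(\bb))$.

\begin{lemma}\label{det}
\leavevmode
\begin{itemize}
\item[(i)] $D_x(\bb)$ is lower semicontinuous in $x$, for pointwise convergence.
\item[(ii)] It is finite if $M/N$ is separable. If $M=N^{1/p}$, it is finite if and only if the completion satisfies $[\widehat N^{1/p}:\widehat N]=[N^{1/p}:N]$.
\item[(iii)] Let $L/N$ be finite separable with basis $\bb'$, and let $\bb$ be a basis of $L^{1/p}/L$. List the extensions of $x$ to $L$ as $w_1,\dots,w_s$, repeated according to local degrees, so that $s=[L:N]$. Then
\[
D_x(\bb'\bb)=\rho D_x(\bb')+\sum_iD_{w_i}(\bb).
\]
\item[(iv)] Let $N=K_1(u)$, and let $\bb$ be a basis of the integral closure of $K_1[u]$ in $M$. If $y\le x$ on $K_1[u]$, then $D_y(\bb)\le D_x(\bb)$.
\end{itemize}
\end{lemma}

\begin{proof}
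If $e\in M$ has characteristic polynomial with coefficients $1,a_1,a_2,\dots$, then $x_M(e)=\min_jx(a_j)/j$. This is continuous in $x$, which gives (i).

By density, $D_x$ can be computed on $M\otimes_N\widehat N$. It is infinite if the seminorm induced there has a kernel. Otherwise, there are $\eps$-orthogonal bases for every $\eps>0$, and they compute $D_x$ up to $\eps[M:N]$. The kernel in question is that of the surjection from $M\otimes\widehat N$ to the product of the completions of $M$. This gives (ii). For (iii), take products of almost orthogonal bases in each factor of $L\otimes\widehat N$.

For (iv), let $\mathcal M$ be the integral closure. Rescaling the $e_i$ does not change the expression defining $D_y$, so we may consider only bases $\be\subset\mathcal M$. Suppose that $\det_\bb\be\in K_1[u]$ has an irreducible factor $\phi$. Then $\sum a_ie_i=\phi e'$ for some $e'\in\mathcal M$ and some polynomials $a_i$, not all zero, of degree less than $\deg\phi$. Choose $i$ minimising $y(a_i)+y_M(e_i)$, and replace $e_i$ by $e'$. The determinant is multiplied by $a_i/\phi$, so its degree drops. Since
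\[
y_M(e')\ge y_M(e_i)+y(a_i/\phi),
\]
the expression defining $D_y$ does not decrease. Hence $D_y$ is a supremum over bases in $\mathcal M$ with determinant in $K_1^*$. Finally, $y=x$ on $K_1^*$ and $y_M\le x_M$ on $\mathcal M$.
\end{proof}

\begin{proposition}\label{real}
Let $L/K$ be separable, and let $v$ be a divisorial valuation of $K$ with $v(t)=1$ for some $t\in K$. Suppose that $w(\Omega)\ge\gamma$ for every divisorial extension $w$ of $v$ to $L$. Then $\lambda(w)\ge\gamma$ for every real valuation $w$ of $L$ extending $v$.
\end{proposition}

\begin{proof}
Let $n=\operatorname{trdeg}L/K$. We use descending induction on the transcendence degree $j$ of the residue field of $w$ over that of $v$. If $j=n$, then $w$ is divisorial and \eqref{divisorial} applies. So assume that $j<n$ and $\lambda(w)<\infty$.

\smallskip\noindent\textbf{Step 1.} We move $w$ in one direction.

Choose $y_1,\dots,y_j\in L$ with algebraically independent residues, and put $y_i=0$ for $i>j$. Let $s_1,\dots,s_n$ be a separating transcendence basis. For $m\gg0$, the elements $u_i:=y_i^p+t^ms_i$ form a separating transcendence basis, and $u_1,\dots,u_j$ have independent residues. Put $K_1:=K(u_1,\dots,u_{n-1})$, $u:=u_n$, $N:=K_1(u)$ and $x:=w|_N$.

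Extend $x$ to $\overline K_1(u)$. For a rational number $h<h_0:=\sup_{a\in\overline K_1}x(u-a)$, choose $a$ with $x(u-a)\ge h$. Let $x_h$ be the Gauss valuation with centre $a$ and $x_h(u-a)=h$. Then
\[
x_h(u-a')=\min\{h,\,x(u-a')\}\qquad\text{for all }a'\in\overline K_1.
\]
So $x_h\le x$ on $K_1[u]$, and $x_h\to x$ as $h\to h_0$. The residue field of $x_h$ is transcendental over that of $K_1$. By induction, $\lambda\ge\gamma$ at every extension of $x_h$ to $L$.

\smallskip\noindent\textbf{Step 2.} We pass to the limit.

List the extensions of $x_h$ as $w_1^h,\dots,w_s^h$, with multiplicities. For $a\in L^*$, the values $w_i^h(a)$ stay bounded as $h\to h_0$, by the Newton polygon of $a$. So along an ultrafilter the $w_i^h$ converge to extensions $w_i$ of $x$. They satisfy $\sum_iw_i(a)=x(\operatorname{Nm}_{L/N}a)$ for all $a$. By weak approximation, they are therefore all the extensions of $x$, with the correct multiplicities. Say $w=w_1$.

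The degree of a field over its subfield of $p$-th powers is unchanged by finite extensions. Since $D_w(\bb)$ is finite, Lemma~\ref{det}(ii) shows that all $D_{w_i}(\bb)$ are finite.

Apply Lemma~\ref{det}(iv) to $L^{1/p}/N$. A change of basis only adds a continuous function, so $\limsup D_{x_h}(\bb'\bb)\le D_x(\bb'\bb)$. By (i), $\liminf D_{x_h}(\bb')\ge D_x(\bb')$. Now (iii) gives
\[
\limsup\sum_iD_{w_i^h}(\bb)\le\sum_iD_{w_i}(\bb).
\]
Each term is lower semicontinuous, so each term converges. Hence $\lambda(w)=\lim\lambda(w_1^h)\ge\gamma$.
\end{proof}

\subsection{A uniform model}

\begin{proposition}\label{uniform}
Let $T$ be a regular projective curve over $\kappa$, and let $L/\kappa(T)$ be separable. Let $f\colon Y\to T$ be a model of $L$ and $z\in T$ a closed point. Suppose that $w(\Omega)\ge\gamma$ for every divisorial extension $w$ of $\ord_z$. Let $G\ge0$ be a Cartier b-divisor with $\bK_Y+G\ge0$ over the generic point of $T$. Then there is a model $Y'\to Y$ such that
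\[
\bK_{Y'}+G\ge(\gamma-5)f^*z
\]
at every divisorial valuation centred over $z$.
\end{proposition}

\begin{proof}
Let $t$ be a uniformiser at $z$, and fix a rational number $\gamma'$ with $\gamma-5<\gamma'<\gamma-4$. The valuations $\xi$ of $L$, of any rank, which dominate $\cO_{T,z}$ form a quasi-compact space. We claim that for each of them there is a basis $\be$ with
\begin{equation}\label{cert}
\xi(e_i)\ge0\ \text{ for all } i,\qquad G(\xi)-\xi(\Delta(\be))\ge\gamma'\xi(t).
\end{equation}
These conditions are open in $\xi$, so finitely many bases then suffice. We conclude by taking a model $Y'$ on which all the corresponding functions $e_i^p$ define morphisms to $\bP^1$.

Suppose first that $\cO_\xi[1/t]=L$. Then $\xi$ has a real coarsening $w$ with $w(t)=1$. By Proposition~\ref{real}, there is a basis with $c\sum w(e_i)-w(\Delta(\be))>\gamma'+4$. Rescaling by powers of $t$ does not change this expression, so we may assume $0<w(e_i)\le1$. As $c\rho\le4$, we get $-w(\Delta(\be))>\gamma'$. These strict inequalities for $w$ imply \eqref{cert}.

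Otherwise, $\cO_\xi[1/t]$ is the ring of a non-trivial valuation $\xi_1$. Choose $\be\subset\cO_\xi^{1/p}$ computing $\bK_Y(\xi)$. By the assumption on $G$, there is an integer $m_0$ with $G(\xi)-\xi(\Delta(\be))\ge-m_0\xi(t)$. The residue field $\Bbbk$ of $\xi_1$ has smaller transcendence degree than $L$, so $[\Bbbk^{1/p}:\Bbbk]<\rho$. Hence the residues of the $e_i$ are linearly dependent over $\Bbbk$. Normalise a relation so that its coefficients lift to $\cO_\xi$ and one of them is $1$. After a unimodular change of basis over $\cO_\xi$, we then have $\xi_1(e_1)>0$. So $\xi(e_1/t^m)\ge0$ for every $m$. Replacing $e_1$ by $e_1/t^m$ increases $-\xi(\Delta(\be))$ by $cm\,\xi(t)$, and \eqref{cert} holds for $m\gg0$.
\end{proof}

\section{Riemann--Roch for valuative series}\label{s-RR}

In this section $L$ has transcendence degree $d\ge2$ over $\kappa$.

\begin{definition}
Let $\Sigma$ be a set of prime divisors on models of $L$ over $\kappa$, and let $g_E\in\R$ for $E\in\Sigma$. Put
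\[
V_m:=\{s\in L:\ord_Es+mg_E\ge0\text{ for all }E\in\Sigma\}.
\]
We call $V_\bullet$ a \emph{valuative series} if $H^0(mA_0)\subseteq V_m\subseteq H^0(mD_0)$ for all $m$, where $A_0$ and $D_0$ are Cartier divisors on a model and $A_0$ is ample.

For a vector bundle $\cE$ on a model, we define $V_m(\cE)$ by the same inequalities. Here $s$ is a rational section of $\cE$, and $\ord_E s$ is taken with respect to the lattice $\cE\otimes\cO_E$.
\end{definition}

Let $P_m$ be the moving parts of $V_\bullet$.

\begin{proposition}\label{first}
For every Cartier b-divisor $G$, the limit $G\cdot\alpha:=\lim G\cdot(P_m/m)^{d-1}$ exists. For every vector bundle $\cE$ of rank $\rho$ on a model,
\[
\dim V_m(\cE)=\rho\dim V_m+\frac{c_1(\cE)\cdot\alpha}{(d-1)!}\,m^{d-1}+o(m^{d-1}).
\]
In particular, if $\ord_EG\ge0$ for all $E\in\Sigma$, then $G\cdot\alpha\ge0$.
\end{proposition}

\begin{proof}
Work on a model $Y$ carrying $\cE$, $A_0$ and $D_0$. Let $A$ be very ample, with $\cE(A)$ and $\cE^\vee(A)$ globally generated. As $A_0$ is big, there is a non-zero $\sigma\in V_{m_0}(-A)$ for some $m_0$. Multiplication by $\sigma$ shows that all the spaces involved have finite dimension.

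\smallskip\noindent\textbf{Step 1.} We make generic choices.

Replace $\kappa$ by a purely transcendental extension $\kappa(u)$. Replace $\Sigma$ by the Gauss extensions of its members, together with all \emph{new} prime divisors of $Y_{\kappa(u)}$, meaning those whose valuation is trivial on $L$. Give the new divisors the weight $g_E=0$. Then each $V_m(\cE)$ is replaced by $V_m(\cE)\otimes\kappa(u)$.

Using the variables $u$ as coefficients, choose a generic section $a$ of $\cO(A)$ and generic maps
\[
\cO(-A)^{\oplus\rho}\hookrightarrow\cE\hookrightarrow\cO(A)^{\oplus\rho}.
\]
Let $T=\sum n_iT_i$ be the divisor of $a$, or of the determinant of one of these maps. By global generation, $T$ contains the centre of no Gauss extension. So the $T_i$ are new, and the pull-back of $T$ to a model of $P_m$ has no exceptional component. The image $V_m|_{T_i}$ of $V_m$ in the function field of $T_i$ defines a birational map for $m\gg0$. Its moving part is the restriction of $P_m$. By Theorem~\ref{cut}(i), the limit $T\cdot\alpha$ exists and
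\begin{equation}\label{restr}
\sum n_i\dim V_m|_{T_i}=\frac{T\cdot\alpha}{(d-1)!}\,m^{d-1}+o(m^{d-1}).
\end{equation}
As $A$ can be any sufficiently positive divisor on any model, $G\cdot\alpha$ exists for all $G$.

\smallskip\noindent\textbf{Step 2.} We prove a lower bound.

Let $\cE'\subset\cE''$ be one of the two inclusions, with determinant divisor $T$. Take a composition series of the sum of the stalks of $\cE''/\cE'$ at the generic points of $T$. It has $n_i$ factors supported on $T_i$. For $j\gg0$, each factor is generated by a global section $s$ of $\cE''(jA)$ lying in the corresponding step of the series. The space $s\sigma^jV_{m-jm_0}\subseteq V_m(\cE'')$ maps onto a copy of $V_{m-jm_0}|_{T_i}$ in that factor. On the other hand, $V_m(\cE')$ maps to zero. By \eqref{restr},
\[
\dim V_m(\cE'')-\dim V_m(\cE')\ge\frac{T\cdot\alpha}{(d-1)!}\,m^{d-1}+o(m^{d-1}).
\]

\smallskip\noindent\textbf{Step 3.} We prove an upper bound.

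The divisor $T$ of $a$ is integral, and $\ord_Ea=0$ for all other $E\in\Sigma$. Hence $V_m/aV_m(-A)=V_m|_T$, and multiplication by $\sigma$ embeds $V_m(A)/aV_m$ in $V_{m+m_0}|_T$. So
\[
\rho\dim V_m(A)-\rho\dim V_m(-A)\le\frac{2\rho A\cdot\alpha}{(d-1)!}\,m^{d-1}+o(m^{d-1}).
\]
The two determinant divisors have classes $\rho A\pm c_1(\cE)$, which add up to $2\rho A$. Thus both inequalities of Step 2 are equalities. Together with $V_m/aV_m(-A)=V_m|_T$, this proves the formula.

For the last assertion, note that $V_m\subseteq V_m(jG)$ whenever $j>0$ and $jG$ is Cartier.
\end{proof}

\begin{theorem}\label{second}
For every model $Y$,
\[
\dim V_m\le\frac{\vol(V)}{d!}\,m^d-\frac{\bK_Y\cdot\alpha}{2(d-1)!}\,m^{d-1}+o(m^{d-1}).
\]
Equality holds if every $E\in\Sigma$ is a divisor on $Y$ and every $g_E$ is an integer.
\end{theorem}

\begin{proof}
The generic fibre of $\cE_Y$ is $L^{1/p}$, and $\cE_Y\otimes\cO_E\subseteq\cO_E^{1/p}$. Hence $V_m(\cE_Y)\subseteq(V_{pm})^{1/p}$, with equality under the stated conditions. The right-hand side has dimension $\rho p^{-d}\dim V_{pm}$ over $\kappa$, where $\rho=[L^{1/p}:L]$. Put $b:=\bK_Y\cdot\alpha/(2(d-1)!)$. Proposition~\ref{first} and \eqref{c1} give
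\[
\dim V_{pm}\ge p^d\dim V_m+(p^d-p^{d-1})\,b\,m^{d-1}+o(m^{d-1}).
\]
Write $\dim V_m=\vol(V)m^d/d!+(\epsilon(m)-b)m^{d-1}$. The inequality becomes $\epsilon(m)\le\epsilon(pm)/p+o(1)$. By Theorem~\ref{cut}(i), $\epsilon(m)=o(m)$. Iterating and summing a geometric series, we find $\epsilon(m)\le o(1)$. In the case of equality, the same argument applies to $-\epsilon$.
\end{proof}

\begin{lemma}\label{sat}
Let $U_\bullet\subseteq V_\bullet$ be a graded subseries with $H^0(mA_0)\subseteq U_m$, and with moving parts $Q_m$. Suppose that $P_j/j\le\sup_mQ_m/m$ at every divisorial valuation, for $j\gg0$. Then $\vol(U)=\vol(V)$.
\end{lemma}

\begin{proof}
Let $N_2,\dots,N_d$ be nef Cartier b-divisors, and take a model determining them and $P_j$. The traces of $Q_m/m$ on it lie between two fixed divisors. They converge to the trace of $\sup Q_m/m$ as $m$ runs through the factorials. So
\[
(P_j/j)\cdot N_2\cdots N_d\le\sup_m\,(Q_m/m)\cdot N_2\cdots N_d .
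\]
Apply this $d$ times, replacing one factor $P_j/j$ at a time. We get
\[
(P_j/j)^d\le\sup\,(Q_{m_1}/m_1)\cdots(Q_{m_d}/m_d)\le\vol(U).\qedhere
\]
\end{proof}

\section{Fibrations over curves}

\subsection{Systems of lattices}
Let $Z'$ be a regular projective curve or surface over a field, whose function field contains $K$. To simplify notation, we rename this function field $K$ and base change $F$ accordingly. Put $d:=n+1$ and $\Omega:=\omega\theta$.

Fix an effective very ample divisor $H$ on $F$ such that the ring with graded pieces $R_m:=H^0(F,mH)\subset L$ is generated in degree one. Put $\nu:=H^n$ and $r_m:=\dim_KR_m$, so that $r_m=\nu m^n/n!+O(m^{n-1})$.

If $Y\to Z'$ is a model with generic fibre $F$, the restriction $\Theta$ of $-\bK_Y$ to $F$ depends only on $(F,\omega)$. By definition, it is a positive rational multiple of the b-divisor of a fractional ideal $\mathfrak b$ on $F$. Its trace on $F$ is $B$, which is effective. Since $F$ is normal, $\mathfrak b\subseteq\cO_F$, and so $\Theta\ge0$. This is the only place where we use that $B$ is effective on $F$.

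Using product bases $(e_iu^{j/p})$, one sees that $\Theta$ commutes with purely transcendental extensions of $K$. For small rational $\tau>0$ and $m$ sufficiently divisible, put
\[
R_m^\tau:=\{s\in R_m:\ddiv s+mH\ge m\tau\Theta\text{ as b-divisors on }F\}.
\]

\begin{definition}
A \emph{system} on $Z'$ is a sequence of vector bundles $\cE_m$ with generic fibres $R_m$, such that $\cE_a\cE_b\subseteq\cE_{a+b}$. We put $\cE_m^\tau:=\cE_m\cap R_m^\tau$. This sheaf is reflexive, hence locally free.

Let $\cE_m^0$ be the reflexive sheaf generated by the monomials of degree $m$ in a fixed basis of $R_1$. A system is \emph{bounded} if $\cE^0_m(-mG)\subseteq\cE_m\subseteq\cE_m^0(mG)$ for some divisor $G$ and all $m$.
\end{definition}

For each prime divisor $\Gamma\subset Z'$, choose a divisorial extension $w_\Gamma$ of $\ord_\Gamma$, standard for almost all $\Gamma$. Let $\cD_m$ be the reflexive sheaf whose lattice at $\Gamma$ is $\{s\in R_m:w_\Gamma(s)\ge0\}$. We call $\cD$, and each of its twists $\cD_m(mG)$, a \emph{divisorial system}.

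Such a system is bounded. Indeed, it agrees with $\cE^0$ at almost all $\Gamma$. At each remaining $\Gamma$, consider the normalisation of the graded $\cO_\Gamma$-algebra generated by our basis. Let $w$ be $w_\Gamma$, or the valuation of a component of the special fibre. For $N\gg0$, the rule $s\mapsto w(s)+N\deg s$ defines a divisorial valuation centred at the vertex of this algebra. By Izumi's theorem \cite{Rees}, any two divisorial valuations centred at the closed point of an excellent normal local ring are linearly comparable. This gives the required bounds.

\subsection{Degrees}
Now let $Z'=T$ be a curve. We call a bounded system \emph{positive} if $f_*\cO_Y(mA_0)\subseteq\cE_m$ for all $m$, for some model $f\colon Y\to T$ with generic fibre $F$ and some ample Cartier divisor $A_0$ extending $H$. Every bounded system becomes positive after twisting by a divisor of large degree.

For a positive system and $m\gg0$, Serre vanishing on $Y$ shows that $\cE_m$ is globally generated and that $H^1(\cE_m)=0$. Hence
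\begin{equation}\label{RRcurve}
\dim H^0(\cE_m)=\deg\cE_m-\tfrac12r_m\deg K_T .
\end{equation}
Extend $\mathfrak b$ to an ideal on $Y$ and take the normalised blow-up. For small $\tau$, there is an ample $\Q$-divisor on it which extends $H-\tau\Theta$ and is at most $A_0$. So $H^1(\cE^\tau_m)=0$ as well, and $H^0(\cE^\tau_m)$ defines a birational map, for $m$ large and divisible. Therefore
\[
\vol(\cE^\tau):=\lim d!\deg\cE_m^\tau/m^d
\]
exists and equals the volume of the series $H^0(\cE^\tau_\bullet)$. We define $\vol(\cE)$ in the same way.

\begin{proposition}\label{curve}
Let $\cE$ be a positive system on $T$.
\begin{itemize}
\item[(i)] Suppose that $\cE$ is divisorial, and put $M:=\sum_za(w_z)z$. Then there is $\beta\in\R$ such that $\vol(\cE^\tau)=\vol(\cE)-d\beta\tau+o(\tau)$ and
\begin{equation}\label{twoterm}
\deg\cE_m=\frac{\vol(\cE)}{d!}\,m^d+\frac{\beta-\nu\deg M}{2\,n!}\,m^n+o(m^n).
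\end{equation}
\item[(ii)] Suppose that $\cE$ agrees with a divisorial system away from a point $z_0$ with $\mu(z_0)>-\infty$. Put
\[
M:=\sum_{z\ne z_0}a(w_z)z+(\mu(z_0)-4)z_0.
\]
If $\beta\in\R$ satisfies $\vol(\cE^\tau)\ge\vol(\cE)-d\beta\tau+o(\tau)$, then \eqref{twoterm} holds with ``$\le$'' in place of ``$=$''.
\end{itemize}
\end{proposition}

\begin{proof}
\textbf{Step 1.} We attach a valuative series to $\cE$.

Put $U_m:=H^0(\cE_m)$, with moving parts $Q_m$. In case (i), $U_\bullet$ is itself a valuative series $V_\bullet$. The set $\Sigma$ consists of the prime divisors of $F$ and the $w_z$, and the weights are integers.

In case (ii), keep these conditions away from $z_0$. Over $z_0$, let $\Sigma$ contain all divisors $E$, with $g_E:=\sup_m\ord_EQ_m/m$. This defines a valuative series $V_\bullet\supseteq U_\bullet$. The hypothesis of Lemma~\ref{sat} holds over $z_0$ by construction, and elsewhere because $\cE_j$ is globally generated for $j\gg0$. So $\vol(V)=\vol(\cE)$ in both cases.

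For $m\gg0$ we have $P_m=mH$ over the generic point of $T$. It follows that $f^*z\cdot\alpha=\nu\deg z$. By \eqref{RRcurve} and Theorem~\ref{second}, for every model $Y'$,
\begin{equation}\label{basic}
\deg\cE_m\le\frac{\vol(\cE)}{d!}\,m^d-\frac{(\bK_{Y'}-f^*K_T)\cdot\alpha}{2\,n!}\,m^n+o(m^n).
\end{equation}
In case (i), equality holds if all the $w_z$ are divisors on $Y'$ and $Y'$ dominates $Y$.

\smallskip\noindent\textbf{Step 2.} We control the boundary.

Fix $\tau$ and $\eps>0$. For $m$ large and divisible, let $Q$ be the moving part of $H^0(\cE^\tau_m)$, and put $G:=(P_m-Q)/(m\tau)$. Then $G\ge0$, and $G\ge\Theta$ over the generic point of $T$. We have $(P_m/m)\cdot\alpha\le\vol(\cE)$. Bounding $Q\cdot\alpha$ from below by the Khovanskii--Teissier inequality, we obtain
\begin{equation}\label{KT}
\tau\,G\cdot\alpha\le\vol(\cE)-\vol(\cE)^{1-1/d}\vol(\cE^\tau)^{1/d}+\eps .
\end{equation}

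\smallskip\noindent\textbf{Step 3.} We prove (i).

Adding a pull-back from $T$ to $-\bK_Y$, we get a Cartier b-divisor $\widetilde\Theta$ which restricts to $\Theta$ on $F$ and vanishes at every $w_z$. Put $\beta:=\widetilde\Theta\cdot\alpha$. Let $Y'\to Y$ be a model on which all the $w_z$ are divisors. By \eqref{nonlog}, $\bK_{Y'}$ and $f^*(K_T+M)-\widetilde\Theta$ agree on $\Sigma$. So \eqref{twoterm} follows from Proposition~\ref{first} and the case of equality in \eqref{basic}.

On $\Sigma$ we have $G\ge\widetilde\Theta$, so $G\cdot\alpha\ge\beta$. By \eqref{KT}, $\vol(\cE^\tau)\le\vol(\cE)-d\beta\tau+O(\tau^2)$.

Conversely, the sections of $j(P_m/m-\tau\widetilde\Theta)$ lie in $H^0(\cE_j^\tau)$. Write $\widetilde\Theta$ as a difference of ample divisors and apply Siu's inequality. This gives
\[
\vol(\cE^\tau)\ge(P_m/m)^d-d\tau\,\widetilde\Theta\cdot(P_m/m)^{d-1}-O(\tau^2).
\]
The error is uniform in $m$, because $P_m/m\le D_0$. Now let $m\to\infty$.

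\smallskip\noindent\textbf{Step 4.} We prove (ii).

By \eqref{KT} and the hypothesis on $\beta$, for any $\eps>0$ we can choose $\tau$ and $G$ in Step 2 with $G\cdot\alpha\le\beta+\eps$. Every divisorial $w$ over $\ord_{z_0}$ satisfies
\[
w(\Omega)\ge\mu(z_0)+1+\ord_{z_0}K_T.
\]
Proposition~\ref{uniform} gives a model $Y'$ such that $\bK_{Y'}+G\ge f^*(K_T+M)$ at all divisors over $z_0$. After enlarging $Y'$, the same inequality holds at the other $w_z$, by \eqref{nonlog}. It holds at the prime divisors of $F$ because $G\ge\Theta$ there. By Proposition~\ref{first},
\[
(\bK_{Y'}-f^*K_T)\cdot\alpha\ge\nu\deg M-\beta-\eps .
\]
Substitute this in \eqref{basic} and let $\eps\to0$.
\end{proof}

\section{The canonical bundle formula}

\subsection{The surface case}
Let $S$ be a regular projective surface over a field, whose function field contains $K$. For a vector bundle $\cE$ and a divisor $A$ on $S$, write $\deg_A\cE:=c_1(\cE)\cdot A$.

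If $A$ is very ample, we can pull systems back to the generic member $T$ of $|A|$. By \S\ref{ss-generic}, divisorial systems pull back to divisorial systems, and $\sum a(w_\Gamma)\Gamma$ pulls back to $\sum a(w_z)z$. The subsheaves $\cE_m^\tau$ are compatible with this pull-back. If $z_0$ is the point over a curve $C$, then $\mu(z_0)=\mu(C)$ by Lemma~\ref{bc}(ii).

Let $C\subset S$ be a regular integral curve with $C^2<0$, and put
\[
c_0:=-C^2-\chi(\cO_C).
\]

\begin{lemma}\label{lattice}
Let $\cD$ be a divisorial system on $S$. There is a bounded system $\cE$, equal to $\cD$ away from $C$, such that
\[
0\le\deg_C\cE_m\le c_0r_m\qquad\text{and}\qquad\deg_C\cE_m^\tau\le c_0r_m .
\]
\end{lemma}

\begin{proof}
\textbf{Step 1.} We construct $\cE$.

A lattice $\Lambda\subset R_m$ over $\cO_{S,C}$ determines a vector bundle $\cE_\Lambda$ which equals $\cD_m$ away from $C$. Call $\Lambda$ \emph{good} if $\cE_\Lambda|_C$ is nef. Good lattices exist, since $\cD_m(-jC)|_C$ is nef for $j\gg0$.

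Recall that direct sums, tensor products and extensions of nef bundles on a curve are nef. So is the target of a generically surjective map from a nef bundle. It follows that sums and products of good lattices are good. Enlarging a lattice by length $l$ changes $\deg_C$ by $lC^2<0$, and good lattices have $\deg_C\ge0$. Hence there is a largest good lattice $\Lambda_m$, and $\Lambda_a\Lambda_b\subseteq\Lambda_{a+b}$. Put $\cE_m:=\cE_{\Lambda_m}$.

\smallskip\noindent\textbf{Step 2.} We bound the degrees.

Suppose that $\cE_m(C)|_C$ has a non-zero section. It spans a line subbundle $\mathcal L$ of non-negative degree. Let $\cE'$ be the preimage of $\mathcal L$ in $\cE_m(C)$. Then $\cE'|_C$ is an extension of $\mathcal L$ by a quotient of $\cE_m|_C$, so it is nef. This contradicts maximality.

Therefore every subsheaf $\mathcal G\subseteq\cE_m|_C$ has $\chi(\mathcal G(C))\le0$, that is, $\deg\mathcal G\le c_0\operatorname{rk}\mathcal G$. Taking $\mathcal G=\cE_m|_C$ gives the first assertion and shows that $c_0\ge0$. Taking $\mathcal G=\cE_m^\tau|_C$ gives the second.

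\smallskip\noindent\textbf{Step 3.} We check that $\cE$ is bounded.

We may assume that $\cD$ is not twisted along $C$. Let $t$ be a local equation of $C$, and put $\Lambda'_m:=\{s\in R_m:w_C(s)\ge0\}$. Since $\cD$ is bounded, $\Lambda_m\supseteq\Lambda_1^m\supseteq t^{bm}\Lambda'_m$ for some integer $b\ge0$.

Write $C$ as a difference of very ample divisors. Proposition~\ref{curve}(i), applied to a twist of $\cD$, shows that $\deg_C\cD_m=O(m^{n+1})$. As $\deg_C\cE_m\ge0$, the length of $\Lambda_m/t^{bm}\Lambda_m'$ is $O(m^{n+1})$.

Let $s\in\Lambda_m$ have $w_C(s)=-j<0$. The image of $st^{bm}\Lambda'_m$ in $\Lambda_{2m}/t^{2bm}\Lambda'_{2m}$ has length at least $(j-1)r_m$. Hence $j=O(m)$, as required.
\end{proof}

\begin{proposition}\label{key}
Suppose that $\mu(C)>-\infty$. For each prime divisor $\Gamma\ne C$, choose a divisorial extension $w_\Gamma$ of $\ord_\Gamma$, standard for almost all $\Gamma$. Then
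\[
M:=\sum_{\Gamma\ne C}a(w_\Gamma)\Gamma+(\mu(C)-4)C\qquad\text{satisfies}\qquad M\cdot C\ge-2c_0 .
\]
\end{proposition}

\begin{proof}
Choose $w_C$ arbitrarily. Let $\cD$ be the resulting divisorial system, and let $\cE$ be given by Lemma~\ref{lattice}. Take $A$ such that $A$ and $A+C$ are very ample. Put $A':=A+bC$, where $b>0$ is the rational number for which $A'\cdot C=0$.

Twist both systems by a large multiple of $A'$. This does not change degrees on $C$, and it makes the systems positive on the generic members of $|A|$ and $|A+C|$.

The class $A'$ is a linear combination of $A$ and $A+C$, and the conclusions of Proposition~\ref{curve}(i) are linear. Moreover, $M$ differs from $\sum_\Gamma a(w_\Gamma)\Gamma$ by a multiple of $C$. So there are real numbers $v_0$ and $\beta$ with
\begin{align*}
\deg_{A'}\cD_m&=\frac{v_0}{d!}\,m^d+\frac{\beta-\nu M\cdot A'}{2\,n!}\,m^n+o(m^n),\\
\lim_m d!\deg_{A'}\cD_m^\tau/m^d&=v_0-d\beta\tau+o(\tau).
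\end{align*}
The two systems agree away from $C$, and $A'\cdot C=0$. Hence
\[
\deg_A\cE_m=\deg_{A'}\cD_m-b\deg_C\cE_m,\qquad \deg_A\cE^\tau_m=\deg_{A'}\cD^\tau_m-b\deg_C\cE^\tau_m .
\]
By Lemma~\ref{lattice}, on the generic member of $|A|$ we have $\vol(\cE)=v_0$ and $\vol(\cE^\tau)\ge v_0-d\beta\tau+o(\tau)$. We also have
\[
\deg_A\cE_m\ge\frac{v_0}{d!}\,m^d+\frac{\beta-\nu M\cdot A'-2bc_0\nu}{2\,n!}\,m^n+o(m^n).
\]
On the other hand, Proposition~\ref{curve}(ii) gives
\[
\deg_A\cE_m\le\frac{v_0}{d!}\,m^d+\frac{\beta-\nu M\cdot A}{2\,n!}\,m^n+o(m^n).
\]
Thus $bM\cdot C=M\cdot(A'-A)\ge-2bc_0$.
\end{proof}

Since $c_0$ does not depend on the fibration, we can now take the Frobenius limit.

\begin{theorem}\label{surface}
Let $C\subset S$ be any integral curve. Let $D=\sum d_\Gamma\Gamma$ be a finite $\R$-divisor with $d_\Gamma\ge\mu_\infty(\Gamma)$ for all $\Gamma$, and $d_C=\mu_\infty(C)$. Then $D\cdot C\ge0$.
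\end{theorem}

\begin{proof}
\textbf{Step 1.} Assume that $C$ is regular with $C^2<0$. In this step, we only require $d_C\le\mu_\infty(C)$ along $C$.

Let $D_1$ be a reduced divisor not containing $C$. We choose it to contain all other components of $D$, and all other prime divisors without a standard valuation. Fix $\eps>0$.

Base change the fibration along the $e$-th power of the Frobenius of $S$, for $e\gg0$. The new base is abstractly isomorphic to $S$, with the same intersection numbers and the same $c_0$. For $\Gamma\subseteq D_1$, the definition of $\mu_\infty$ and \eqref{nonlog} provide valuations with $a(w_\Gamma)\le p^e(d_\Gamma+\eps)$. For the remaining $\Gamma\ne C$ we take standard valuations. The new value of $\mu(C)$ is at least $p^ed_C$. Since $C^2<0$, Proposition~\ref{key} yields
\[
p^e(D+\eps D_1)\cdot C-4C^2\ge-2c_0 .
\]
Divide by $p^e$, then let $e\to\infty$ and $\eps\to0$.

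\smallskip\noindent\textbf{Step 2.} Let $\pi\colon S'\to S$ be the blow-up of a closed point, with exceptional curve $E$. If $\mu_\infty(E)>\ord_E\pi^*D$, then Step 1 applies to $\pi^*D+\eps E$ and $E$, for small $\eps>0$. It gives $\eps E^2\ge0$, which is absurd.

So $\pi^*D$ and the strict transform $C'$ of $C$ again satisfy the hypotheses of the theorem, and $\pi^*D\cdot C'=D\cdot C$. After finitely many blow-ups, $C'$ is regular with negative square, and Step 1 applies.
\end{proof}

\subsection{General case}

\begin{theorem}\label{main}
Let $Z'$ be a normal projective alteration of $Z$. Then:
\begin{itemize}
\item[(i)] the numbers $\mu_\infty(\Gamma)\le\mu(\Gamma)$ are finite for every prime divisor $\Gamma\subset Z'$;
\item[(ii)] the sums $M^\infty_{Z'}=\sum\mu_\infty(\Gamma)\Gamma$ and $M_{Z'}=\sum\mu(\Gamma)\Gamma$ converge absolutely in the space of numerical classes, and are finite if $(F_{\overline K},B_{\overline K})$ has a log resolution;
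\item[(iii)] the class of $M^\infty_{Z'}$ is movable.
\end{itemize}
\end{theorem}

Together with Proposition~\ref{inv}, this proves Theorem A.

\begin{proof}
Let $\ell:=\dim Z$. Choose a smooth projective alteration $\pi\colon Z''\to Z'$ \cite{dJ}. By Proposition~\ref{inv}, $\pi_*M^\infty_{Z''}=(\deg\pi)M^\infty_{Z'}$. Moreover, $\mu_\infty\le\mu$ everywhere and $\mu\le0$ at almost all prime divisors. So we may assume that $Z'$ is smooth. We write $M:=M^\infty_{Z'}$.

\smallskip\noindent\textbf{Step 1.} We prove convergence.

Let $A$ be very ample on $Z'$, and let $T$ be the generic complete intersection curve of $|A|$. Put $S:=T\times\bP^1$ and $C:=T\times\{0\}$. The valuation of $C$ is trivial on $K$. By \eqref{logpull} and the log canonicity of all the pairs $(F_{K^{1/p^e}},B)$, the argument of Lemma~\ref{bc}(iii) gives $\mu_\infty(C)=0$.

Let $D\ge M$ be a finite $\R$-divisor. By Proposition~\ref{inv} and \S\ref{ss-generic}, its pull-back to $S$ satisfies the hypotheses of Theorem~\ref{surface}. Hence $D\cdot A^{\ell-1}\ge0$. As almost all coefficients of $M$ are non-positive, they are all finite, and
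\[
\sum_\Gamma|\mu_\infty(\Gamma)|\,\Gamma\cdot A^{\ell-1}<\infty .
\]
This gives (i) and the convergence in (ii). It also gives (iii) if $\ell=1$.

A log resolution of the geometric generic fibre spreads out to a log smooth family over an open subset of an alteration of $Z$. Log smoothness is stable under base change, so $\mu_\infty$ vanishes at the divisors meeting this open set. Thus $0=\mu_\infty\le\mu\le0$ at almost all prime divisors of $Z'$. This completes the proof of (ii). From now on, $\ell\ge2$.

\smallskip\noindent\textbf{Step 2.} We claim that, on every smooth projective alteration $Z''$ of $Z$,
\begin{equation}\label{N}
M^\infty_{Z''}\cdot\Gamma\cdot N_1\cdots N_{\ell-2}\ge0
\end{equation}
for every effective divisor $\Gamma$ and all nef classes $N_i$.

We may assume that $\Gamma$ is prime and that the $N_i$ are very ample. Let $S$ be their generic complete intersection, and let $C$ be the preimage of $\Gamma$. Apply Theorem~\ref{surface} to the pull-back of a finite divisor $D\ge M^\infty_{Z''}$ with the same coefficient along $\Gamma$. Then let $D$ converge to $M^\infty_{Z''}$.

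\smallskip\noindent\textbf{Step 3.} Let $\pi\colon Z''\to Z'$ be a smooth projective alteration, and put $M'':=M^\infty_{Z''}$. We claim that $G:=\pi^*M-M''$ is effective.

By Proposition~\ref{inv}, $G$ is supported on the finitely many divisors contracted by $\pi$. Write $G=G^+-G^-$ with $G^\pm$ effective and without common components. Suppose that $G^-\ne0$, and let $i:=\dim\pi(G^-)\le\ell-2$. Let $A''$ be ample on $Z''$, and put $\Xi:=(\pi^*A)^i\cdot(A'')^{\ell-2-i}$.

The class $G^-\cdot\Xi$ is orthogonal to all pull-backs from $Z'$, but not to $A''$. Also $(\pi^*A)^2\cdot\Xi>0$. By the Hodge index theorem, $(G^-)^2\cdot\Xi<0$. However, \eqref{N} gives
\[
0\le M''\cdot G^-\cdot\Xi=(G^--G^+)\cdot G^-\cdot\Xi\le(G^-)^2\cdot\Xi,
\]
a contradiction.

\smallskip\noindent\textbf{Step 4.} We show that $M$ is pseudo-effective.

We use Theorem~\ref{cut}(ii), replacing the birational models by smooth alterations and dividing intersection numbers by their degrees. For $P$ nef on $Z''$, Step 3 and \eqref{N} give
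\[
P^{\ell-1}\cdot\pi^*M\ge P^{\ell-1}\cdot M''\ge0.
\]
So $\vol(A+tM)$ is non-decreasing in $t$ for as long as $A+tM$ is big. Hence $A+tM$ is big for all $t\ge0$.

\smallskip\noindent\textbf{Step 5.} We show that $A+M$ is movable for every ample $\Q$-divisor $A$. Letting $A\to0$ then proves (iii).

Take a sequence of decompositions $\pi^*(A+M)\equiv P+N$ as in Theorem~\ref{cut}(ii), on smooth alterations. We suppress the index of the sequence and write $A$ for $\pi^*A$. Put
\[
U:=N-G\equiv A+M''-P,\qquad a_i:=U^+\cdot P^i\cdot A^{\ell-1-i}.
\]
Since $G\ge0$, we have $U^+\le N$, and therefore $a_{\ell-1}\to0$.

For $0\le i\le\ell-2$, let $\Xi:=P^i\cdot A^{\ell-2-i}$. By \eqref{N} and the Hodge index theorem,
\[
a_i\le U^+\cdot(A+M'')\cdot\Xi=U^+\cdot(U+P)\cdot\Xi\le(U^+)^2\cdot\Xi+a_{i+1}\le\frac{a_{i+1}^2}{P^2\cdot\Xi}+a_{i+1}.
\]
The denominator is bounded away from $0$, by the Khovanskii--Teissier inequality. By descending induction, $a_0\to0$.

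As $G$ is contracted by $\pi$, we get $N\cdot A^{\ell-1}=U\cdot A^{\ell-1}\le a_0\to0$. So the effective classes $\pi_*N/\deg\pi$ tend to zero. Hence $A+M$ is the limit of the movable classes $\pi_*P/\deg\pi$.
\end{proof}

\subsection{Consequences}

\begin{corollary}\label{cor}
Let $Z'$ be a normal projective alteration of $Z$.
\begin{itemize}
\item[(i)] The moduli part $M_{Z'}$ is pseudo-effective. If $Z$ is a curve, then $\deg M_Z\ge0$.
\item[(ii)] If $\bM^\infty$ descends to an $\R$-Cartier divisor on $Z'$, then this divisor is nef.
\item[(iii)] If $\bM^{(e)}=p^e\bM$ for all $e$, then $\bM$ is nef and commutes with all alterations.
\end{itemize}
\end{corollary}

\begin{proof}
Part (i) follows from $M_{Z'}\ge M^\infty_{Z'}$. In (iii) we have $\bM=\bM^\infty$, and Lemma~\ref{bc}(i) squeezes $\mu$ on any finite extension between $\mu_\infty$ and $\mu$. For (ii), we may assume $\ell\ge2$. Given a curve $C\subset Z'$, take a smooth alteration $\pi\colon Z''\to Z'$ with a prime divisor $\Gamma$ mapping onto $C$. By Proposition~\ref{inv}, $M^\infty_{Z''}=\pi^*M^\infty_{Z'}$. If the $N_i$ are ample, the left-hand side of \eqref{N} is a positive multiple of $M^\infty_{Z'}\cdot C$.
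\end{proof}

The following quotient construction shows that the wild part cannot be omitted from Theorem A.

\begin{example}\label{ex}
Let $G=\mathbb Z/p$ act on $Y=\bP^1\times\bP^1$ by $(x,y)\mapsto(x+1,y+1)$, and on an ordinary elliptic curve $E$ by translations. Let $X:=(E\times Y)/G$ and $Z:=Y/G$. Then $X$ is smooth and $K_X\sim_\Q f^*K_Z$.

The fibration becomes a product over $k(Y)$, so $\bM^\infty=0$. Since $E\times Y\to X$ is \'etale, $\mu(v)$ equals the logarithmic different of $k(Y)/k(Z)$ at $v$. The only fixed point on $Y$ is $(\infty,\infty)$, so $M_Z=0$.

The group acts trivially on the exceptional curve of the blow-up $Y'$ of this point. So this curve is wildly ramified over $Z':=Y'/G$, and $M_{Z'}$ is a positive multiple of a curve with negative self-intersection. Thus $\bM=\bW$ is not nef.
\end{example}

\end{document}
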